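\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\let\e=\varepsilon
\let\pt=\partial
\let\O=\Omega
\let\f=\varphi
\let\d=\delta
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\ip}{(\mathbf{I}-\mathbf{P})}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ff}{\mathfrak{f}}
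\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nq}{\|q\|_\Lambda}
\title[A Kinetic Gas Flow Around a Moving Obstacle]{Hydrodynamic Limit of a Kinetic Gas Flow Around a Towed or Free Obstacle at Arbitrary Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
A rigid body of arbitrary shape moves in a Boltzmann gas that fills the rest of $\R^3$, and reflects the molecules diffusely. The body is either towed or left to obey Newton's laws. We construct global renormalized solutions for all data of finite relative entropy. As the Knudsen and Mach numbers go to zero, we prove that such solutions converge strongly, along subsequences, to Leray solutions of the Navier-Stokes-Fourier system around the body. The force, the torque and the motion of the body converge as well. The result holds for all times and all Reynolds numbers, and the data need not be small, smooth or well prepared.
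\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a bounded body that travels through a fluid at rest at infinity. The first quantity one wants to know is the force on the body. For the incompressible Navier-Stokes equations, weak solutions in the sense of Leray exist globally in time at every Reynolds number, even when the body moves under the action of that force \cite{Se}. For a gas there is a more fundamental description by the Boltzmann equation, in which the force is the momentum deposited by the molecules. We show that the second description converges to the first.

Flows past a fixed obstacle have been treated by perturbation methods. Ukai and Asano \cite{UA} constructed slow steady flows at a fixed Knudsen number. Esposito, Guo and Marra \cite{EGM} obtained their Navier-Stokes limit at small Reynolds number, and Dong, Ni and Zhang \cite{DNZ} treated small steady flows driven by a tangential wall velocity. The unsteady problem was studied by Jung \cite{Ju} and by Guo and Jung \cite{GJ}. The last paper allows any velocity at infinity, but it requires well prepared data and stops when the fluid solution loses regularity.

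For large data and all times one must use the renormalized solutions of DiPerna and Lions \cite{DL}. Their convergence to Leray solutions was the program of Bardos, Golse and Levermore \cite{BGL}, completed by Golse and Saint-Raymond \cite{GSR1,GSR2}; see also \cite{LM,LeM}. Fixed walls are treated in \cite{MS,SR,JM,JZ}, where the existence theory for reflecting walls is that of Mischler \cite{Mi}. Moving and free boundaries for the Boltzmann equation are studied in \cite{DZ,CDL}, and bodies in a collisionless gas in \cite{CMP}.

To our knowledge, no hydrodynamic limit of the Boltzmann equation was known for a freely moving body, even for smooth solutions. Nor was the force known to converge for renormalized solutions, even on a fixed obstacle. The obstruction is that these solutions conserve momentum only up to a defect measure, and the entropy bound allows this measure to be as large as the Navier-Stokes stress.

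\medskip
We now formulate the problem. Let $\O\subset\R^3$ be a bounded connected open set of class $C^2$ such that $\O^c=\R^3\setminus\overline\O$ is connected. Let
\[\mathcal R=\{x\mapsto \mathbf a+\mathbf b\times x\}\simeq\R^6\]
be the space of rigid velocity fields. A force together with a torque is a linear form on $\mathcal R$. We call it a \emph{load} and write the pairing with a dot. A \emph{motion} is a locally Lipschitz path $X(t)$ of isometries of $\R^3$ with $X(0)=\mathrm{Id}$. We set
\[\O_t=X(t)\O,\qquad w(t)=\pt_tX\circ X^{-1}\in\mathcal R,\qquad \D=\{(t,x):t\ge0,\ x\in\O_t^c\}.\]
The unit normal $n$ on $\pt\O_t$ points into the body. The distribution function $F\ge0$ satisfies
\begin{equation}\label{B}
\T F:=\e\pt_tF+v\cdot\nabla F=\e^{-1}Q(F,F)\quad\text{in }\D\times\R^3,\qquad F|_{t=0}=F^\ini,
\end{equation}
where $0<\e\le1$ and
\[Q(F,F)=Q^+-Q^-=\iint B\,(F'F'_*-FF_*)\dd v_*\dd\omega .\]
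Here $v'=v-((v-v_*)\cdot\omega)\omega$ and $v'_*=v+v_*-v'$. We take hard potentials with Grad's cutoff: $B=|v-v_*|^\lambda b_0(|\cos\vartheta|)$, where $\vartheta$ is the angle between $\omega$ and $v-v_*$, $0\le\lambda\le1$, and $b_0$ is continuous with $0<b_0(s)\lesssim s$ on $(0,1]$. Hard spheres are included. The state at infinity is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. We extend $F$ by $\mu$ inside the body and put
\[G=F/\mu,\qquad\av{\phi}=\int\phi\,\mu\dd v,\qquad \mathrm d\Lambda=B\mu\mu_*\dd v\dd v_*\dd\omega .\]

On the wall the relative velocity of a molecule is $\xi=v-\e w$. The \emph{diffuse reflection} condition is
\begin{equation}\label{bc}
\Gamma=a\quad\text{for }\xi\cdot n<0,\qquad\text{where }\ \Gamma=\frac F{\mu(\xi)},\quad a=\av\Gamma_+<\infty ,
\end{equation}
and $\av\cdot_+$ is the mean for the probability measure $\sqrt{2\pi}\,\mu(\xi)(\xi\cdot n)_+\dd v$. For a classical solution the load on the body is
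\begin{equation}\label{load}
\fF\cdot\f=\e^{-2}\int_{\pt\O_t}\int F\,(v\cdot\f)(\xi\cdot n)\dd v\dd S,\qquad\f\in\mathcal R .
\end{equation}

We consider two cases. For a \emph{towed} body, $X$ is a given smooth motion. A \emph{free} body has density $\varrho(t)=\varrho_0\circ X(t)^{-1}$, where $\varrho_0$ is bounded above and below by positive constants in $\O$ and vanishes outside. It has a given initial velocity $w^\ini$ and is subject to a bounded continuous acceleration field $\Phi(t,x)$, for instance gravity. Its momentum, its kinetic energy and the applied load are
\[\fP\cdot\f=\int\varrho\,w\cdot\f\dd x,\qquad K=\frac12\int\varrho|w|^2\dd x,\qquad\ff\cdot\f=\int\varrho\,\Phi\cdot\f\dd x .\]
Newton's laws read $\dot\fP=\fF+\ff$.

For weak solutions the load is defined by the balance of momentum. We call a field $\f\in C_c^\infty([0,\infty)\times\R^3)$ \emph{admissible} if it coincides with some $\f^\sharp\in C_c^\infty([0,\infty);\mathcal R)$ in a neighborhood of $\{(t,x):x\in\overline\O_t\}$. With $h(z)=z\log z-z+1$, set
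\begin{gather*}
\m=\e^{-1}\av{vG},\qquad\Pi=\e^{-2}\av{v\otimes v\,(G-1)},\qquad\fe=\e^{-2}\av{h(G)},\\
\mathsf D=\frac14\int(G'G'_*-GG_*)\log\frac{G'G'_*}{GG_*}\dd\Lambda,\qquad \J=\av{h(\Gamma)}_+-h(a)=a\av{h(\Gamma/a)}_+ .
\end{gather*}
The last quantity is the Darroz\`es-Guiraud information \cite{DG}. We write $\E^\ini=\int\fe^\ini\dd x$.

\begin{definition}\label{defK}
A \emph{renormalized solution} consists of a motion $X$, a function $F\ge0$, a measurable family $\fM_t$ of measures on $\R^3$ with values in the nonnegative symmetric matrices, and a load-valued Radon measure $\fF$ on $[0,\infty)$, with the following properties.
\begin{enumerate}
\item On almost every maximal characteristic $s\mapsto(t+\e s,x+sv,v)$ in $\D\times\R^3$, endpoints included, $Q^\pm$ are locally integrable, $F$ is locally absolutely continuous, and \eqref{B} holds. The end values satisfy the initial condition and \eqref{bc}.
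\item Mass is conserved:
\begin{equation}\label{mass}
\pt_t\av{G-1}+\nabla\cdot(\m+w\1_{\O_t})=0\quad\text{in }(0,\infty)\times\R^3 .
\end{equation}
For every admissible $\f$,
\begin{equation}\label{mom}
\iint(\m\cdot\pt_t\f+\Pi:\nabla\f)\dd x\dd t+\iint\nabla\f:\mathrm d\fM_t\dd t+\int\m^\ini\cdot\f(0)\dd x=\int\f^\sharp\cdot\mathrm d\fF .
\end{equation}
\item Let
\[\E(t)=\int\fe\dd x+\frac12\operatorname{tr}\fM_t(\R^3)+\int_0^t\Big(\frac1{\e^4}\int\mathsf D\dd x+\frac1{\sqrt{2\pi}\,\e^3}\int_{\pt\O_s}\J\dd S\Big)\dd s .\]
For almost every $t$, in the towed case
\begin{equation}\label{entT}
\E(t)\le\E^\ini-\int_{[0,t]}w\cdot\mathrm d\fF,
\end{equation}
and in the free case
\begin{equation}\label{entF}
\fP(t)=\fP^\ini+\fF([0,t])+\int_0^t\ff,\qquad\E(t)+K(t)\le\E^\ini+K^\ini+\int_0^tw\cdot\ff .
\end{equation}
\end{enumerate}
\end{definition}

The measure $\fM$ is the defect measure of Lions and Masmoudi \cite{LM}. By Lemma \ref{dalembert} below, $\fF$ is determined by $X$ and $F$ alone. In particular it is given by \eqref{load} for classical solutions.

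\medskip
We turn to the limit problem. The linearized operator $L\phi=\iint B\mu_*(\phi+\phi_*-\phi'-\phi'_*)\dd v_*\dd\omega$ is self-adjoint and nonnegative on $L^2(\mu\dd v)$. It is a compact perturbation of multiplication by $\nu(v)\simeq(1+|v|)^\lambda$, and its null space is spanned by $1,v,|v|^2$; see \cite{CIP,LeM}. Let $\P$ be the orthogonal projector on that space. If $\P\phi=0$, let $\hat\phi$ solve $L\hat\phi=\phi$, $\P\hat\phi=0$. Put
\[\sA=v\otimes v-\tfrac13|v|^2\mathbf I,\quad\sB=\tfrac12v(|v|^2-5),\qquad\fv=\tfrac1{10}\av{\sA:\hat\sA},\quad\kappa=\tfrac2{15}\av{\sB\cdot\hat\sB}.\]
The Navier-Stokes-Fourier system is
\begin{equation}\label{NSF}
\begin{gathered}
\pt_tU+U\cdot\nabla U+\nabla p=\fv\Delta U,\quad\nabla\cdot U=0,\quad\pt_t\theta+U\cdot\nabla\theta=\kappa\Delta\theta\quad\text{in }\D,\\
U=w,\quad\theta=0\quad\text{on }\pt\O_t .
\end{gathered}
\end{equation}

\begin{definition}\label{defN}
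A \emph{weak solution} of \eqref{NSF} consists of a motion $X$ and of functions $U,\theta$ that belong to $L^\infty(0,T;L^2(\R^3))\cap L^2(0,T;H^1(\R^3))$ for all $T$, with $\nabla\cdot U=0$, and with $U=w$, $\theta=0$ in $\O_t$. The equation for $\theta$, with datum $\theta^\ini$, holds against $C_c^\infty(\D)$. The functional
\[\mathcal N(\f)=\iint_\D\big(U\cdot\pt_t\f+(U\otimes U-2\fv DU):\nabla\f\big)+\int_{\O^c}U^\ini\cdot\f(0),\qquad DU=\tfrac12(\nabla U+\nabla U^{\mathsf T}),\]
vanishes on solenoidal $\f\in C_c^\infty(\D)$. The \emph{hydrodynamic load} is the distribution $\fF_0(\f^\sharp)=\mathcal N(\f)$, where $\f$ is solenoidal and admissible. In the free case we also require
\begin{equation}\label{newton}
-\int_0^\infty\fP\cdot\pt_t\f^\sharp\dd t-\fP^\ini\cdot\f^\sharp(0)=\fF_0(\f^\sharp)+\int_0^\infty\ff\cdot\f^\sharp\dd t .
\end{equation}
\end{definition}

Note that $\D$ contains the initial time. For a smooth solution, $\fF_0$ is the force and torque of the surface stress $pn-2\fv(DU)n$. The energy is
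\[\E_0(t)=\frac12\int_{\O_t^c}\Big(|U|^2+\frac52\theta^2\Big)+\int_0^t\!\!\int\Big(2\fv|DU|^2+\frac52\kappa|\nabla\theta|^2\Big).\]

\noindent{\bf Notation}. We write $|\cdot|_p$ for the norm of $L^p(\mu\dd v)$ and $\|\cdot\|_\Lambda$ for the norm of $L^2(\mathrm d\Lambda)$. Both are taken at fixed $(t,x)$. Following \cite{GSR2,SR}, we use the fluctuations
\[g=\frac2\e(\sqrt G-1),\qquad q=\frac2{\e^2}\big(\sqrt{G'G'_*}-\sqrt{GG_*}\big),\qquad\P g=\rho_\e+u_\e\cdot v+\theta_\e\frac{|v|^2-3}2 .\]
The index $\e$ is often omitted.

\medskip
We can now state our results.

\begin{theorem}\label{exist}
Let $\e\in(0,1]$, and let $F^\ini\ge0$ satisfy $\E^\ini<\infty$. Then a global renormalized solution exists for every towed body, and for every free body with any $w^\ini\in\mathcal R$.
\end{theorem}

\begin{theorem}\label{main}
Let $\e\to0$ along a sequence, and let $(X_\e,F_\e,\fM_\e,\fF_\e)$ be any renormalized solutions for a given towed or free body. Assume that $\E_\e^\ini\to E^\ini<\infty$, that $g_\e^\ini\rightharpoonup g^\ini$ in $L^2(\mu\dd x\dd v)$, and, in the free case, that $w_\e^\ini\to w^\ini$. Then there are a subsequence and a global weak solution $(X,U,\theta)$ of \eqref{NSF}, with data $U^\ini=\av{vg^\ini}$ and $\theta^\ini=\frac15\av{(|v|^2-5)g^\ini}$, such that:
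\begin{itemize}
\item $X_\e\to X$ locally uniformly, and $w_\e\to w$ in $L^p_\loc([0,\infty))$ for all $p<\infty$;
\item strongly in $L^1_\loc(\D;L^1((1+|v|^2)\dd v))$,
\begin{equation}\label{conv}
\frac{F_\e-\mu}\e\longrightarrow\Big(U\cdot v+\theta\,\frac{|v|^2-5}2\Big)\mu ;
\end{equation}
\item the force and the torque converge: for all $\f^\sharp\in C_c^\infty([0,\infty);\mathcal R)$,
\begin{equation}\label{convF}
\int\f^\sharp\cdot\mathrm d\fF_\e\longrightarrow\fF_0(\f^\sharp);
\end{equation}
\item the energy inequality holds. In the free case, $\E_0(t)+K(t)\le E^\ini+K^\ini+\int_0^tw\cdot\ff$ for almost every $t$. In the towed case, $-\int\alpha'\E_0\dd t\le\alpha(0)E^\ini-\fF_0(\alpha w)$ for all nonincreasing $\alpha\in C_c^\infty([0,\infty))$.
\end{itemize}
\end{theorem}

\begin{remark}
Up to a subsequence, the hypotheses say only that $\E^\ini_\e$ and $w^\ini_\e$ are bounded. For $F_\e^\ini=\mu(v-\e U^\ini(x))$ with any $U^\ini\in L^2$, we have $E^\ini=\frac12\|U^\ini\|_{L^2}^2$, and the last statement gives Leray's inequality.
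\end{remark}

\begin{remark}
Take a towed body with constant velocity $w=-\mathfrak u$. A Galilean transformation turns it into the fixed obstacle of \cite{EGM,GJ}, with the Maxwellian $\mu(v-\e\mathfrak u)$ at infinity. Theorem \ref{main} gives the limit of the flow and of its drag for every $\mathfrak u$, past any singularity of the fluid.
\end{remark}

\begin{remark}
Leray solutions are not known to be unique, so the limit is taken along subsequences, and we obtain no rate. Steady flows with a wake have infinite energy and are not among our data. The proof of \eqref{convF} uses that there is a single body in the whole space. Several bodies, or a body in a container, are not covered.
\end{remark}

Let us describe the proof. Sections \ref{sec:ent}--\ref{sec:bal} derive approximate balance laws away from the wall. We follow the strategy of \cite{GSR2} and work with a renormalized equation. We need a local version of the nonlinear compactness theorem of \cite{GSR1,GSR2}, and we give a short proof which uses only the $L^2$ averaging lemma. In Section \ref{sec:bc} the no-slip condition is obtained from the Darroz\`es-Guiraud information, as in \cite{MS} for a fixed wall.

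For ill prepared data, the gas and the body may oscillate together at frequencies of order $\e^{-1}$. In Section \ref{sec:ac} we show that these oscillations are radiated away. The tool is a semiclassical measure in the time variable, which we take from M\'etivier and Schochet \cite{MeS}.

The renormalized equation does not see the true load, and the true balance \eqref{mom} contains an uncontrolled stress. In Section \ref{sec:force} we compare the two. The pointwise bounds of Lemma \ref{point} show that the excess stress has finite total mass in the limit, and the comparison shows that it is in equilibrium in the fluid. We do not prove that it vanishes. We prove instead that such a stress exerts no net force or torque on a single body, for the same reason as in d'Alembert's paradox.

Theorem \ref{exist} is proved in Section \ref{sec:ex}. We couple the gas to the body by an explicit scheme with adaptive time steps, and we pass to the limit by the methods of \cite{DL,Mi}.

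\section{Entropy estimate}\label{sec:ent}

For fixed $v$, $\T$ is a constant vector field and $\D$ is a Lipschitz domain. By the area formula, almost every characteristic line meets $\pt\D$ transversally in a locally finite set. Integration along the lines gives Green's formula
\begin{equation}\label{green}
\iiint_{\D\times\R^3}(f\,\T\psi+\psi\,\T f)=\int_0^\infty\!\!\int_{\pt\O_t}\!\int f\psi\,\xi\cdot n\dd v\dd S\dd t-\e\iint f\psi\big|_{t=0}.
\end{equation}
It holds for Lipschitz $\psi$ of compact support whenever $f$, $\T f$ and the end values of $f$ are integrable on bounded sets.

We shall use Young's inequality $zy\le h(z)+e^y-1$. It implies $|z-1|y\le h(z)+e^y-1-y$ for $y\ge0$. Taking $y=\e(1+|v|^2)/4\d$, we get, as in \cite{BGL},
\begin{equation}\label{young}
(1+|v|^2)\frac{|G-1|}\e\le4\d\,\frac{h(G)}{\e^2}+\frac4\d\,e^{(1+|v|^2)/4},\qquad0<\e\le\d .
\end{equation}
Set
\[N=|g|_2,\qquad\tilde N=N+\e^{1/3}\nq^{2/3},\qquad g^\flat=\min(|g|,\e^{-1}).\]
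Since $h(z)\ge(\sqrt z-1)^2$ and $(y-z)\log(y/z)\ge4(\sqrt y-\sqrt z)^2$,
\begin{equation}\label{basic}
N^2\le4\fe,\qquad\tfrac14\nq^2\le\e^{-4}\mathsf D,\qquad\av{(\sqrt\Gamma-\sqrt a)^2}_+\le\J .
\end{equation}

\begin{lemma}\label{point}
The following statements hold at almost every $(t,x)$. If $\phi\in L^2(\mu\dd v)$ and $\P\phi=0$, then
\begin{equation}\label{flux}
\e^{-1}\av{\phi g}=-\int\hat\phi\,q\dd\Lambda+\mathcal Q_\phi(g),
\end{equation}
where $\mathcal Q_\phi$ is a quadratic form on $L^2(\mu\dd v)$ of norm $\lesssim|\phi|_2$, and $\mathcal Q_\phi(\P g)=\frac14\av{\phi(\P g)^2}$. Moreover,
\begin{gather}
|\ip g|_2\lesssim\e(\nq+N^2),\label{relax}\\
|g^\flat|_3\lesssim\tilde N,\qquad|(1+|v|)g|_2^2\lesssim\fe+\tilde N^2,\qquad|\m-u_\e|\lesssim\e N(\fe+\tilde N^2)^{1/2},\label{weight}\\
\Pi=\e^{-1}(\rho_\e+\theta_\e)\mathbf I-\int\hat\sA q\dd\Lambda+\Sigma_\e,\qquad|\Sigma_\e|\lesssim\fe+\e^{2/3}\nq^{4/3}.\label{stress}
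\end{gather}
\end{lemma}

\begin{proof}
We have $q=\e^{-1}(g'+g'_*-g-g_*)+\frac12(g'g'_*-gg_*)$ and $\av{\phi g}=\int\hat\phi\,(g+g_*-g'-g'_*)\dd\Lambda$. This gives \eqref{flux} with
\[\mathcal Q_\phi(g)=\frac12\int(\hat\phi'-\hat\phi)\,gg_*\dd\Lambda .\]
The kernel $\int B(\hat\phi'-\hat\phi)\dd\omega$ has squared norm in $L^2(\mu\mu_*\dd v\dd v_*)$ at most
\[C\int|v-v_*|^\lambda\hat\phi^2\dd\Lambda\lesssim|\nu\hat\phi|_2^2\lesssim|\phi|_2^2 .\]
If $g=\P g$, squaring the identity $g+g_*=g'+g_*'$ gives $\mathcal Q_\phi(g)=\frac14\av{\hat\phi L(g^2)}=\frac14\av{\phi g^2}$. Estimate \eqref{relax} follows from \eqref{flux} by duality.

Since $g^\flat\le|\P g|+\min(|\ip g|,\e^{-1})$, interpolation between $L^2$ and $L^\infty$ gives
\[|g^\flat|_3\lesssim N+\e^{1/3}(\nq+N^2)^{2/3}.\]
This is $\lesssim\tilde N$ if $\e N\le1$. If $\e N>1$, then simply $g^\flat\le N$. Next, where $|g|\le2/\e$ we have $|g|\le2g^\flat$. Elsewhere $g^2\le4G/\e^2$ and $g^\flat=1/\e$, so Young's inequality gives
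\[(1+|v|^2)g^2\le32\big(\e^{-2}h(G)+(g^\flat)^2e^{(1+|v|^2)/8}\big).\]
As $e^{|v|^2/8}\in L^3(\mu\dd v)$, H\"older's inequality yields the second bound in \eqref{weight}. The remaining statements follow from $G-1=\e g+\frac14\e^2g^2$, with $\Sigma_\e=\mathcal Q_\sA(g)+\frac14\av{v\otimes v\,g^2}$.
\end{proof}

Fix $\chi\in C_c^\infty(\{|x|<2\})$ with $\chi=1$ for $|x|\le1$. For $\f^\sharp=\mathbf a+\mathbf b\times x$ and $R\ge1$, put
\begin{equation}\label{lift}
\f^\sharp_R=\tfrac12\operatorname{curl}\big(\chi(x/R)(\mathbf a\times x-|x|^2\mathbf b)\big).
\end{equation}
This field is solenoidal, has compact support and equals $\f^\sharp$ for $|x|\le R$. Also $|\nabla\f^\sharp_R|\lesssim|\mathbf a|+|\mathbf b|$, uniformly in $R$. From now until the end of Section \ref{sec:force}, we assume the hypotheses of Theorem \ref{main}.

\begin{proposition}\label{unif}
For each $T$, the functions $\E_\e$ and $w_\e$ are bounded in $L^\infty(0,T)$ as $\e\to0$.
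\end{proposition}

\begin{proof}
In the free case $|w\cdot\ff|\lesssim1+K$, so \eqref{entF} and Gronwall's lemma bound $\E+K$. A bound on $K$ controls the velocity of the center of mass and the angular velocity, hence $X_\e$ and $w_\e$.

In the towed case let $W=w_R$, where $R$ is so large that $\overline\O_t\subset\{|x|<R\}$ for $t\le T$. By \eqref{mom} and \eqref{entT}, for almost every $t\le T$,
\[\E(t)\le\E^\ini+\Big[\int\m\cdot W\Big]_0^t-\int_0^t\Big(\int(\m\cdot\pt_tW+\Pi:\nabla W)+\int\nabla W:\mathrm d\fM_s\Big)\dd s .\]
By \eqref{young} and \eqref{stress}, for $\e\le\d$ we have $|\m|\lesssim\d\fe+C_\d$ and $|\Pi:\nabla W|\lesssim\fe+\d\nq^2+C_\d$. We integrate over the support of $W$ and choose $\d$ small. This gives $\E(t)\le C+C\int_0^t\E$, and Gronwall's lemma applies.
\end{proof}

In particular, $\tilde N$ and $|(1+|v|)g|_2$ are bounded in $L^2$ on bounded sets of $(t,x)$. We pass to a subsequence such that $X_\e\to X$ locally uniformly and, weakly in $L^2$ on bounded time intervals,
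\[w_\e\rightharpoonup w,\qquad g\rightharpoonup g_0,\qquad q\rightharpoonup q_0 .\]
From now on $\O_t$ and $\D$ refer to the limit motion, and $\K$ denotes an arbitrary compact subset of $\D$. For small $\e$, $\K$ lies in the gas. Both $g_0$ and $q_0$ vanish in the body. By \eqref{relax}, $g_0=\rho+u\cdot v+\frac12\theta(|v|^2-3)$. We put $U=u+w\1_{\O_t}$.

\begin{lemma}\label{ren}
Let $\beta$ be Lipschitz and piecewise $C^1$ on $[0,\infty)$, constant for large arguments, with $\beta(1)=0$. Put $f=\e^{-1}\beta(G)$ and $b(z)=\sqrt z\,\beta'(z)$. Then $|f|\lesssim g^\flat$ and, in the gas,
\begin{equation}\label{S}
\T f=S:=\iint B\mu_*\Big(b(G)\sqrt{G_*}\,q+\frac{\e^2}4\beta'(G)q^2\Big)\dd v_*\dd\omega .
\end{equation}
On bounded sets of $(t,x,v)$, the term $S_1=b(G)\iint B\mu_*q\dd v_*\dd\omega$ is bounded in $L^2$, and $S-S_1=O(\e)$ in $L^1$.
\end{lemma}

\begin{proof}
Use the chain rule along characteristics and the identity $G'G_*'-GG_*=\e^2q\sqrt{GG_*}+\frac14\e^4q^2$. Since $\sqrt{G_*}=1+\frac12\e g_*$, we have $|S-S_1|_1\lesssim\e\nq|(1+|v|)g|_2+\e^2\nq^2$.
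\end{proof}

\section{Compactness of $\P g$}

Let $\chi_\d$ be a mollifier in $x$.

\begin{lemma}\label{aver}
Let $f$ be as in Lemma \ref{ren} and let $\phi(v)$ be a polynomial. Then
\[\lim_{\d\to0}\limsup_{\e\to0}\|\av{\phi f}-\chi_\d*\av{\phi f}\|_{L^2(\K)}=0,\]
and $\av{\phi f}^2$ is equi-integrable on $\K$.
\end{lemma}

\begin{proof}
The function $f$ is bounded in $L^\infty_tL^2(\mu\dd x\dd v)$. Hence large velocities and small times contribute uniformly little. We may therefore replace $f$ by $\tilde f=\zeta f$, where $\zeta(t,x,v)$ is a smooth cutoff with compact support in the interior of $\D\times\R^3$. By Lemma \ref{ren}, $\T\tilde f$ is the sum of a term bounded in $L^2$ and a term $O(\e)$ in $L^1$. For $0<s<1$ put
\[f_s(t,x,v)=\frac1s\int_0^s\tilde f(t-\e\sigma,x-\sigma v,v)\dd\sigma .\]
Then $\tilde f-f_s=A_1+A_2$ with $\|A_1\|_{L^2}\lesssim s$ and $\|A_2\|_{L^1}\lesssim\e s$. Since $\|\tilde f\|_{L^\infty}\lesssim\e^{-1}$,
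\[\|\tilde f-f_s\|_{L^2}^2\le\|\tilde f-f_s\|_{L^2}\|A_1\|_{L^2}+\|\tilde f-f_s\|_{L^\infty}\|A_2\|_{L^1}\lesssim s .\]
On the other hand, $\|f_s\|_{L^2}+\|\T f_s\|_{L^2}\lesssim1/s$. The $L^2$ averaging lemma \cite{GLPS}, applied in the time variable $t/\e$, bounds $\av{\phi f_s}$ in $L^2_tH^{1/2}_x$ by this quantity, uniformly in $\e$. This proves the first claim. The second follows because $\chi_\d*\av{\phi f}$ is bounded in $L^\infty$ for fixed $\d$.
\end{proof}

\begin{proposition}\label{comp}
The functions $N^2$ and $\tilde N^2$ are equi-integrable on $\K$, and
\begin{equation}\label{micro}
|(1+|v|)^{1/2}\ip g|_2\to0\quad\text{in }L^2(\K).
\end{equation}
If $\beta$ is a bounded Borel function, of class $C^2$ near $1$, with $\beta(1)=0$, then
\begin{equation}\label{lin}
|\e^{-1}\beta(G)-\beta'(1)\P g|_{5/2}\to0\quad\text{in }L^2(\K).
\end{equation}
\end{proposition}

\begin{proof}
\underline{Step 1}. For $\ell\ge9$ let
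\[f_\ell=\e^{-1}\min(|G-1|,\ell),\qquad M_\ell=\av{f_\ell},\qquad r_\ell=|g\1_{G>\ell}|_2 .\]
Since $h(z)\ge z(\log z-1)$, we have $r_\ell^2\lesssim\fe/\log\ell$. Where $G\le\ell$ we have $|g|\le2f_\ell\le2\ell/\e$. Thus
\[|g|_1\le2M_\ell+r_\ell,\qquad N^2\le r_\ell^2+4\ell\e^{-1}M_\ell .\]
All norms on the range of $\P$ are equivalent, so $N\lesssim|g|_1+|\ip g|_2$. By \eqref{relax},
\[N\le C(M_\ell+r_\ell+\e\nq+\e N^2),\]
with $C$ independent of $\ell$. If $C\e N\le\frac12$, the last term can be absorbed. Otherwise $\e^{-1}<2CN$, and then $N^2\le r_\ell^2+8C\ell M_\ell N$. In both cases
\[N\lesssim\ell M_\ell+r_\ell+\e\nq .\]
By Lemma \ref{aver}, $M_\ell^2$ is equi-integrable. Letting $\e\to0$ and then $\ell\to\infty$, we see that $N^2$ is equi-integrable. So is $\tilde N^2$.

\noindent\underline{Step 2}. By \eqref{relax}, $|\ip g|_2\to0$ in measure. It is bounded by $N$, so it tends to zero in $L^2(\K)$. Interpolation with the second bound in \eqref{weight} gives \eqref{micro}.

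Finally, $|\e^{-1}\beta(G)-\beta'(1)g|\lesssim\e g^2$. Hence the norm $|\cdot|_1$ of $\e^{-1}\beta(G)-\beta'(1)\P g$ tends to zero in measure. Its norm $|\cdot|_3$ is $\lesssim\tilde N$ by \eqref{weight}. Interpolation and Vitali's theorem give \eqref{lin}.
\end{proof}

\section{Balance laws}\label{sec:bal}

In this section and the next we fix
\[\beta(z)=\min(z,2)-1,\qquad f=\e^{-1}\beta(G),\qquad b(z)=\sqrt z\,\1_{z<2}.\]
Let $s_\e=\frac15\av{(|v|^2-5)g}=\frac15(3\theta_\e-2\rho_\e)$. Here $o(1)$ denotes a quantity that tends to zero in $L^1(\K)$ for every $\K$.

\begin{proposition}\label{bal}
There are functions $\tilde u_\e,\tilde s_\e,\pi_\e$, with $\tilde u_\e-u_\e\to0$ and $\tilde s_\e-s_\e\to0$ in $L^2(\K)$, such that
\begin{align}
\pt_t\tilde u_\e+\nabla\cdot\Big(u_\e\otimes u_\e-\int\hat\sA q\dd\Lambda\Big)+\nabla\pi_\e&=o(1)+\nabla\cdot o(1),\label{balu}\\
\pt_t\tilde s_\e+\nabla\cdot\Big(\theta_\e u_\e-\frac25\int\hat\sB q\dd\Lambda\Big)&=o(1)+\nabla\cdot o(1).\label{bals}
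\end{align}
The equations hold against $C_c^\infty(\D)$, with initial values that converge weakly to $U^\ini$ and $\theta^\ini$.
\end{proposition}

\begin{proof}
Let $\zeta$ be $v$ or $\frac15(|v|^2-5)$, and put $\zeta_\e=\zeta\1_{|v|\le\e^{-1/4}}$. By \eqref{S},
\begin{equation}\label{moment}
\pt_t\av{\zeta_\e f}+\e^{-1}\nabla\cdot\av{v\zeta_\e f}=\e^{-1}\av{\zeta_\e S}.
\end{equation}
The two moments $\av{\zeta_\e f}$ are $\tilde u_\e$ and $\tilde s_\e$. They are close to $u_\e$ and $s_\e$ by \eqref{lin}. Their initial values converge because $|f|\lesssim|g|$ and $|f-g|\lesssim\e g^2$.

\noindent\underline{Step 1}. We show that the right side of \eqref{moment} is $o(1)$. The part quadratic in $q$ is $O(\e^{1/2}\nq^2)$. In the linear part, replacing $\zeta_\e$ by $\zeta$ costs $O(\e)\nq(1+\fe)^{1/2}$, by the Gaussian decay of $\mu$. The function $q$ is symmetric in $v,v_*$ and changes sign when primed and unprimed velocities are exchanged. Since $\zeta$ and $\P g$ are collision invariants,
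\[\int\zeta q\,\big(\e^{-1}+\tfrac12\P g+\tfrac12(\P g)_*\big)\dd\Lambda=0 .\]
We subtract this identity and are left with $\int\zeta qE\dd\Lambda$, where
\[E=\Big(\frac{b(G)-1}\e-\frac12\P g\Big)+\frac12b(G)\,(\ip g)_*+\frac12(b(G)-1)(\P g)_* .\]
Each of the three terms tends to zero in $L^2(\K;L^2(\zeta^2\mathrm d\Lambda))$. For the first use \eqref{lin}, and for the second use \eqref{micro}. The norm of the third in $L^2(\zeta^2\mathrm d\Lambda)$ is $\lesssim|b(G)-1|_{5/2}N$. The first factor is bounded and tends to zero in measure, and $N^2$ is equi-integrable.

\noindent\underline{Step 2}. Since $|f|\le\e^{-1}$, we may replace $\zeta_\e$ by $\zeta$ in the flux. Apart from a multiple of the identity, the fluxes are $\e^{-1}\av{\phi f}$ with $\phi=\sA$ and $\phi=\frac25\sB$. Where $G\le2$ we have $f-g=\frac14\e g^2$, and elsewhere $|f-g|\lesssim|g|$. By \eqref{lin},
\[\e^{-1}\av{\phi(f-g)}=\tfrac14\av{\phi(g\1_{G\le2})^2}+O\big(N|\e^{-1}\1_{G>2}|_{5/2}\big)=\tfrac14\av{\phi(\P g)^2}+o(1).\]
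Together with \eqref{flux} and \eqref{micro}, this gives
\[\e^{-1}\av{\phi f}=\tfrac12\av{\phi(\P g)^2}-\int\hat\phi\,q\dd\Lambda+o(1).\]
It remains to note that $\frac12\av{\sA(\P g)^2}=u_\e\otimes u_\e-\frac13|u_\e|^2\mathbf I$ and $\frac12\av{\sB(\P g)^2}=\frac52\theta_\e u_\e$.
\end{proof}

\section{Boundary conditions}\label{sec:bc}

\begin{proposition}\label{wall}
For every $T$, the functions $U$ and $\theta$ belong to $L^2(0,T;H^1(\R^3))$. In $(0,\infty)\times\R^3$,
\begin{gather}
\nabla\cdot U=0,\qquad\int\hat\sA q_0\dd\Lambda=2\fv DU,\qquad\int\hat\sB q_0\dd\Lambda=\tfrac52\kappa\nabla\theta,\label{const}\\
2\fv|DU|^2+\tfrac52\kappa|\nabla\theta|^2\le\tfrac14\|q_0\|_\Lambda^2 .\label{diss}
\end{gather}
\end{proposition}

Since $U=w$ and $\theta=0$ in the body, this contains the boundary conditions in \eqref{NSF}.

\begin{proof}
\underline{Step 1}. We compute the trace of $f$, for bounded $t$ and $v$. Errors are measured in $L^1(|\xi\cdot n|\dd v\dd S\dd t)$. On the wall $G=\Gamma E$, where $E=\mu(\xi)/\mu(v)=1+\e w_\e\cdot v+O(\e^2)$. By \eqref{bc}, \eqref{basic} and Proposition \ref{unif}, $\sqrt\Gamma-\sqrt a=O(\e^{3/2})$. The map $z\mapsto\beta(z^2)$ is Lipschitz, so
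\[f=\e^{-1}\beta(a)+\e^{-1}\big(\beta(aE)-\beta(a)\big)+O(\e^{1/2}).\]
The middle term is uniformly bounded, and it equals $a\,w_\e\cdot v+O(\e)$ where $a\le\frac32$.

Let $\tilde n$ be a compactly supported $C^1$ extension of $n$ that moves with the body. Apply \eqref{green} to $|\beta(G)|=\e|f|$ with $\psi=\alpha(t)\zeta(|v|)\,v\cdot\tilde n$, where $\alpha$ and $\zeta$ are nonnegative cutoffs. By Lemma \ref{ren}, the interior and initial terms are $O(\e)$. Hence $\iint\alpha|\beta(a)|\dd S\dd t=O(\e)$, and $a\to1$ in measure. Therefore
\begin{equation}\label{trace}
f-\e^{-1}\beta(a)-w_\e\cdot v\to0\quad\text{on the wall}.
\end{equation}

\noindent\underline{Step 2}. Take $\psi\in C_c^\infty((0,\infty)\times\R^3)$, and $\phi\in C_c^\infty(\R^3_v)$ with $\av{v\phi}=0$. Apply \eqref{green} to $f$ and $\psi\phi\mu$. The term $\e^{-1}\beta(a)$ in \eqref{trace} is multiplied by $\av{\phi\,\xi\cdot n}=O(\e)$, so it disappears in the limit. Since $v\cdot\nabla(w_\e\cdot v)=0$, the divergence theorem in the body shows that the wall term converges to
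\[-\int\!\!\int_{\O_t}\av{\phi\,(w\cdot v)v}\cdot\nabla\psi .\]
In the interior, $f\rightharpoonup g_0$. Also $S\rightharpoonup\iint B\mu_*q_0\dd v_*\dd\omega$, because $b(G)$ is bounded and tends to $1$ in measure. We obtain
\[\nabla\cdot\Big\langle v\phi\Big(\rho+U\cdot v+\theta\frac{|v|^2-3}2\Big)\Big\rangle=\int\phi\,q_0\dd\Lambda\quad\text{in }(0,\infty)\times\R^3 .\]
By density this holds for all $\phi\in L^2(\nu\mu\dd v)$ with $\av{v\phi}=0$. The choices $\phi=1,\hat\sA,\hat\sB$ and the invariance of $L$ under isometries give \eqref{const}. The $H^1$ bounds follow, since $\|\nabla U\|_{L^2}^2=2\|DU\|_{L^2}^2$ for solenoidal fields in $L^2(\R^3)$.

For \eqref{diss}, put $\phi=\sA:DU+\sB\cdot\nabla\theta$. The left side equals $\av{\phi\hat\phi}$. By \eqref{const} and the symmetries of $q_0$,
\[\av{\phi\hat\phi}=\frac14\int(\hat\phi+\hat\phi_*-\hat\phi'-\hat\phi'_*)q_0\dd\Lambda\le\frac12\av{\phi\hat\phi}^{1/2}\|q_0\|_\Lambda .\qedhere\]
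\end{proof}

\section{Decay of the acoustic waves}\label{sec:ac}

\begin{proposition}\label{strong}
We have $\rho+\theta=0$. Moreover, $g\to g_0$ in $L^2(\K;L^2(\mu\dd v))$ and $w_\e\to w$ in $L^2_\loc([0,\infty))$.
\end{proposition}

\begin{proof}
Let $\mathscr H=L^2(\R^3;\mathbb C^5)$, with scalar product $(\cdot,\cdot)$ linear in the first argument. Fix $T$ and put
\[Z_\e=(\rho_\e,\ u_\e+w_\e\1_{X_\e(t)\O},\ \theta_\e),\qquad Z=(\rho,U,\theta),\qquad Y_\e=\1_{(0,T)}(Z_\e-Z).\]
Then $Y_\e\rightharpoonup0$ in $L^2(\R;\mathscr H)$.

\noindent\underline{Step 1}. Let $\hat\R=\R\cup\{\infty\}$. Along a subsequence, $Y_\e$ has a semiclassical measure in time; see \cite{Ge,MeS}. That is, there are a finite measure $\varpi$ on $[0,T]\times\hat\R$ and nonnegative trace class operators $\mathsf M(t,\tau)$ on $\mathscr H$ such that
\begin{equation}\label{scm}
\lim_{\e\to0}\Big\|\sum_lc_l(-i\e\pt_t)\big[\alpha_l\,(Y_\e,\Psi_l)\big]\Big\|_{L^2(\R)}^2=\int(\mathsf M\Psi,\Psi)\dd\varpi,\qquad\Psi=\sum_l\overline{\alpha_l(t)c_l(\tau)}\,\Psi_l ,
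\end{equation}
for all finite families $\alpha_l\in C_c(\R)$, $c_l\in C(\hat\R)$, $\Psi_l\in\mathscr H$. Indeed, the commutators $[\alpha_l,c_l(-i\e\pt_t)]$ tend to zero in norm. The coordinates of $Y_\e$ in an orthonormal basis therefore generate a nonnegative Hermitian matrix of measures. Its trace $\varpi$ is finite, and $\mathsf M$ is its density with respect to $\varpi$.

We use two consequences of \eqref{scm}. In both, $J\subset(0,T)$ is an open interval, and the conclusion holds for $\varpi$-almost every $(t,\tau)\in J\times\hat\R$ and every $Y$ in the range of $\mathsf M(t,\tau)$.
\begin{itemize}
\item[(A)] If $\Psi\in C(\overline J;\mathscr H)$ and $(Z_\e,\Psi)$ is relatively compact in $L^2(J)$, then $(Y,\Psi(t))=0$.
\item[(B)] Let $\Psi_0,\Psi_1\in\mathscr H$. Suppose that
\[\e\pt_t\big[(Z_\e,\Psi_0)+r_1\big]+(Z_\e,\Psi_1)=r_2+\e r_3,\]
where $r_1,r_2\to0$ in $L^2(J)$ and $r_3$ is bounded in $L^1(J)$. Then $i\tau(Y,\Psi_0)+(Y,\Psi_1)=0$ if $\tau\in\R$, and $(Y,\Psi_0)=0$ if $\tau=\infty$.
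\end{itemize}
For (A), take $c_l=1$ and approximate $\Psi$ uniformly by finite sums. For (B), the weak limit first gives $(Z,\Psi_1)=0$. Multiply the equation by $\alpha\in C_c^\infty(J)$ and apply $(1+\e\pt_t)^{-1}$, whose norm from $L^1$ to $L^2$ is $O(\e^{-1/2})$. Put $c_0=i\tau/(1+i\tau)$ and $c_1=1/(1+i\tau)$. Since $c_0(0)=0$, the contribution of $(Z,\Psi_0)$ tends to zero. Hence the left side of \eqref{scm} vanishes for these symbols, and (B) follows.

\noindent\underline{Step 2}. Write $Y=(\rho_Y,U_Y,\theta_Y)$. We apply (A) and (B) to countable dense families of test functions, on intervals with rational endpoints.

Test functions supported inside the body show, by (A), that $\rho_Y=\theta_Y=0$ and $DU_Y=0$ in $\O_t$. Thus $U_Y$ is rigid in $\O_t$. In the towed case $U_Y=0$ there.

For $\psi(x)$ supported in the fluid, \eqref{bals} bounds $\int\tilde s_\e\psi\dd x$ in $W^{1,1}(J)$. By (A),
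\begin{equation}\label{Y1}
3\theta_Y=2\rho_Y\quad\text{in }\O_t^c .
\end{equation}

In \eqref{mass} we have $\av{G-1}=\e(\rho_\e+\frac14\e N^2)$. By \eqref{weight}, $\m-u_\e\to0$ in $L^2(0,T;L^1_\loc(\R^3))$. By (B),
\begin{equation}\label{Y2}
i\tau\rho_Y+\nabla\cdot U_Y=0\ \text{ in }\R^3\quad(\tau\in\R),\qquad\rho_Y=0\quad(\tau=\infty).
\end{equation}

Now let $\f\in C_c^\infty(\R^3)$ coincide with a rigid field $\f^\sharp$ near $\overline\O_t$ for $t\in\overline J$. In the towed case take $\f^\sharp=0$ and omit the term $\fP_\e\cdot\f^\sharp$ below. By \eqref{mom}, \eqref{entF} and \eqref{stress},
\begin{equation}\label{tot}
\frac{\mathrm d}{\mathrm dt}\Big(\int\m\cdot\f+\fP_\e\cdot\f^\sharp\Big)-\frac1\e\int(\rho_\e+\theta_\e)\nabla\cdot\f\quad\text{is bounded in }L^1(J).
\end{equation}
First take $\f^\sharp=0$. The weak limit gives $\nabla(\rho+\theta)=0$ in $\O_t^c$. Since $\rho+\theta\in L^2$, it vanishes. Also, by (B),
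\begin{equation}\label{Y3}
i\tau U_Y+\nabla(\rho_Y+\theta_Y)=0\ \text{ in }\O_t^c\quad(\tau\in\R),\qquad U_Y=0\ \text{ in }\O_t^c\quad(\tau=\infty).
\end{equation}
Next take $\f$ solenoidal. The expression differentiated in \eqref{tot} is then compact in $L^2(J)$. It differs from $(Z_\e,\Psi)$, where $\Psi(t)=(0,(\1_{\O_t^c}+\varrho(t))\f,0)$, by a term that tends to zero in $L^2(J)$. Here we put $\varrho=\1_{\O_t}$ in the towed case. By (A),
\begin{equation}\label{Y4}
\int(\1_{\O_t^c}+\varrho)\,U_Y\cdot\f=0 .
\end{equation}

\noindent\underline{Step 3}. We show that $Y=0$. If $\tau\in\R\setminus\{0\}$, then \eqref{Y1}, \eqref{Y2} and \eqref{Y3} give
\[\Delta\rho_Y+\tfrac35\tau^2\rho_Y=0\quad\text{in }\O_t^c .\]
By Rellich's theorem \cite{Re}, a square integrable solution of this equation in a connected exterior domain is zero. So $Y=0$ in $\O_t^c$. The same holds for $\tau=\infty$, directly from those three relations. In both cases \eqref{Y4}, with the fields \eqref{lift}, gives $U_Y=0$ in a free body as well.

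If $\tau=0$, then $\rho_Y=\theta_Y=0$ by \eqref{Y1} and \eqref{Y3}, and $U_Y$ is solenoidal in $\R^3$ by \eqref{Y2}. Subtract from $U_Y$ the extension \eqref{lift} of the rigid field $U_Y|_{\O_t}$. The difference is solenoidal in $\R^3$ and vanishes in $\O_t$. It is therefore an $L^2$ limit of solenoidal fields in $C_c^\infty(\O_t^c)$; see \cite[Chapter III]{Ga}. So we may take $\f=\overline{U_Y}$ in \eqref{Y4}, and $U_Y=0$.

Thus $\mathsf M=0$, and $(Y_\e,\Psi)\to0$ in $L^2(0,T)$ for every $\Psi\in\mathscr H$. Taking $\Psi$ supported in the body gives the convergence of $w_\e$. By dominated convergence, $\chi_\d*Y_\e\to0$ in $L^2_\loc$ for each $\d$. Lemma \ref{aver} and Proposition \ref{comp} then give the convergence of $g$.
\end{proof}

\section{The force on the obstacle}\label{sec:force}

\subsection{Stresses of finite mass}

\begin{lemma}\label{dalembert}
Let $\Sigma$ be a measure with values in the symmetric matrices, of finite mass on $[0,T]\times\R^3$ for every $T$. Suppose that $\int\nabla\f:\mathrm d\Sigma=0$ for all solenoidal $\f\in C_c^\infty(\D)$. Then the same identity holds for all solenoidal admissible $\f$.
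\end{lemma}

\begin{proof}
Let $\f$ vanish for $t\ge T$. For large $R$, the field $\f-\f^\sharp_R$ is solenoidal and belongs to $C_c^\infty(\D)$. The matrix $\nabla\f^\sharp_R$ is antisymmetric for $|x|<R$, and it is bounded uniformly in $R$. Hence
\[\Big|\int\nabla\f:\mathrm d\Sigma\Big|=\Big|\int\nabla\f^\sharp_R:\mathrm d\Sigma\Big|\lesssim|\Sigma|\big([0,T]\times\{|x|\ge R\}\big).\]
The right side tends to zero as $R\to\infty$.
\end{proof}

The conclusion fails for stresses that are only square integrable. The viscous stress, which carries the drag, is an example. This is why the small factor in front of $\nq^{4/3}$ in \eqref{stress} is needed.

\subsection{Proof of Theorem \ref{main}}
The convergence of the motion follows from Propositions \ref{unif} and \ref{strong}. We have $\e^{-1}(G-1)=g+\frac14\e g^2\to g_0$ in $L^1(\K;L^1(\mu\dd v))$. With \eqref{young} and $\rho=-\theta$, this gives \eqref{conv}. The same two facts at $t=0$ show that $\m_\e^\ini\rightharpoonup U^\ini$ in $L^1_\loc$.

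By Propositions \ref{wall} and \ref{strong}, we can pass to the limit in \eqref{balu} and \eqref{bals}. Since $s_\e\to\theta$, we obtain the equation for $\theta$, and $\mathcal N(\f)=0$ for solenoidal $\f\in C_c^\infty(\D)$.

By \eqref{stress} and Proposition \ref{unif}, $\Sigma_\e+\fM_\e$ is the sum of a term of bounded mass on $[0,T]\times\R^3$ and a term that tends to zero in $L^1_\loc$. Along a subsequence it converges vaguely to a symmetric measure $U\otimes U+\Sigma$, where $\Sigma$ has finite mass on each strip $[0,T]\times\R^3$.

Let $\f$ be solenoidal and admissible for $X$. Then it is admissible for $X_\e$ when $\e$ is small. We pass to the limit in \eqref{mom}, using \eqref{stress}, \eqref{const} and the antisymmetry of $\nabla\f$ in the body. We find
\[\int\f^\sharp\cdot\mathrm d\fF_\e\longrightarrow\mathcal N(\f)+\int\nabla\f:\mathrm d\Sigma .\]
If $\f\in C_c^\infty(\D)$, both the left side and $\mathcal N(\f)$ vanish. So Lemma \ref{dalembert} applies, and the last integral is zero for every solenoidal admissible $\f$. This proves \eqref{convF}. In the free case, \eqref{newton} is now the limit of the first relation in \eqref{entF}.

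It remains to prove the energy inequality. As $z\to1$, we have $h(z)\sim2(\sqrt z-1)^2$. For each $\d>0$, $g\1_{|G-1|\le\d}\rightharpoonup g_0$. Also $\av{g_0^2}=|U|^2+\frac52\theta^2$ in $\D$. With \eqref{basic}, \eqref{diss} and weak lower semicontinuity, these facts give
\[\int\eta\,\E_0\dd t\le\liminf_{\e\to0}\int\eta\,\E_\e\dd t\qquad\text{for all }0\le\eta\in C_c([0,\infty)).\]
We integrate \eqref{entT} against $-\alpha'$, or the inequality in \eqref{entF} against $\eta$, and let $\e\to0$. In the towed case the right side converges by \eqref{convF}. In the free case the other terms converge because $w_\e$ converges strongly.\qed

\section{Construction of the solution}\label{sec:ex}

We prove Theorem \ref{exist}. The parameter $\e$ is now fixed, and constants may depend on it.

\subsection{The approximate problem}
Let $k\ge3$. Put $G_k^\ini=\min(k,\max(k^{-1},G^\ini))$ for $|x|+|v|\le k$, and $G_k^\ini=1$ elsewhere. This does not increase $h(G^\ini)$. Let $Q_k=Q_k^+-F\nu_k$ be the collision operator with kernel $B\1_{|v|^2+|v_*|^2\le k^2}$, divided by $1+k^{-1}\int|F|\dd v$. In $Q_k^+$ and $\nu_k$ we replace $F$ by $|F|$. As in \cite{DL}, $Q_k$ is globally Lipschitz on $L^1_v$, and $|Q_k(F)|\le C_k\|F\|_{L^\infty_v}\1_{|v|\le k}$. We solve
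\begin{equation}\label{app}
\T F=\e^{-1}Q_k(F),\qquad\Gamma=\sigma:=k^{-1}+(1-k^{-1})\min(|a|,k)\quad\text{for }\xi\cdot n<0 .
\end{equation}

\begin{lemma}\label{appl}
Let $X$ be smooth on $[t_0,t_1]$. Suppose that at time $t_0$
\[c\mu^2\le F\le C\mu^{1/2},\qquad(1+|v|^2)(F-\mu)\in L^1,\]
with $c,C>0$. Then \eqref{app} has a solution on $[t_0,t_1]$ that satisfies bounds of the same form.
\end{lemma}

\begin{proof}
Given $(F,a)$, insert them into the right sides of \eqref{app} and solve along characteristics. Call the solution $\tilde F$, and put $\tilde a=\av{\tilde\Gamma}_+$. For differences, in $L^1$ norms with weight $e^{-\gamma t}$, integration along characteristics gives
\[\e\gamma\|\d\tilde F\|+(2\pi)^{-1/2}\|\d\tilde a\|\le C_k\|\d F\|+(1-k^{-1})(2\pi)^{-1/2}\|\d a\| .\]
For large $\gamma$ this is a contraction on $(\mu+L^1)\times L^1$. A bound $|F|\le C_1e^{C_2t}\mu^{1/2}$, with $C_1$ and $C_2$ large, is preserved by the iteration. The fixed point satisfies the lower bound because $\nu_k$ is bounded and $\sigma\ge1/k$. The weighted $L^1$ bound holds because the inflow is Gaussian and $Q_k=0$ for $|v|>k$.
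\end{proof}

By concatenation we obtain a solution $F_k$ for every piecewise smooth motion. Its entropy balance is justified by the bounds of Lemma \ref{appl}. On the wall,
\[\mu\,h(G)=\mu(\xi)h(\Gamma)+\e F\,w\cdot(v-\tfrac12\e w)+\mu(v)-\mu(\xi).\]
The flux of the last two terms is $-\e w\cdot n$, which has zero integral over $\pt\O_t$. Define $\fF_k$ by \eqref{load} with $v\cdot\f$ replaced by $(v-\frac12\e w)\cdot\f$. Define $\E_k$ as $\E$, with $\fM=0$, with the entropy production of $Q_k$, and with $\J$ replaced by $\J_k=\J+h(a)-h(\sigma)$. Then
\begin{equation}\label{entk}
\E_k(t)=\E_k(0)-\int_0^tw\cdot\fF_k\dd s .
\end{equation}
Since $\sigma$ lies between $1$ and $a$, we have $\J_k\ge\J\ge0$. Since $h'\ge\log k$ on $[k,\infty)$,
\begin{equation}\label{leak}
|a-\sigma|\le\frac{\J_k}{\log k}+\frac{1+2\sigma}k .
\end{equation}

\begin{lemma}\label{tr}
Let $\d>0$, and suppose that $|w|\le C_*$ on $[0,t]$, where $t\le T$. If $k$ is large, depending only on $\d,T,C_*$, then
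\begin{equation}\label{trk}
\int_0^t\Big(|\fF_k|+\int_{\pt\O_s}(a+\sigma)\dd S\Big)\dd s\le\d\,\E_k(t)+C\Big(1+\int_0^t\E_k\Big),
\end{equation}
with $C=C(\d,T,C_*,\E^\ini)$.
\end{lemma}

\begin{proof}
Apply Green's formula on $[0,t]$ with $\psi=v\cdot\tilde n$, where $\tilde n$ is as in Section \ref{sec:bc}. The collision term vanishes. On the wall,
\[\int F(v\cdot n)(\xi\cdot n)\dd v=\int F(\xi\cdot n)^2\dd v+\frac{\e\,w\cdot n}{\sqrt{2\pi}}(a-\sigma)\ge\frac\sigma2-C|a-\sigma| .\]
By Young's inequality, $\av{(1+|v|^2)G}\lesssim1+\fe$, and $\av{|v|G}\le\d_1\fe+C_{\d_1}$ for every $\d_1>0$. These control the other terms. With \eqref{leak}, we obtain \eqref{trk} for $a+\sigma$, with an arbitrarily small coefficient in front of $\E_k(t)$. Young's inequality for $\Gamma/a$ gives $\av{(1+|\xi|)\Gamma}_+\le\d_2\J+C_{\d_2}a$, and this bounds $\fF_k$. We choose first $\d_2$, then $\d_1$, and then $k$.
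\end{proof}

\subsection{The motion of the body}
In the towed case, \eqref{entk}, \eqref{trk} and Gronwall's lemma bound $\E_k$ on $[0,T]$, uniformly for large $k$.

In the free case we construct the motion by steps, starting from $t_0=0$ and $\fP_0=\fP^\ini$. After time $t_j$, let the body move as a force-free rigid body with constant momentum $\fP_j$. This motion is smooth and conserves $K$. Solve \eqref{app} along it, up to the time $t_{j+1}$ defined by
\[t_{j+1}-t_j+\int_{t_j}^{t_{j+1}}|\fF_k+\ff|\dd s=\frac1k .\]
Then put $\fP_{j+1}=\fP_j+\int_{t_j}^{t_{j+1}}(\fF_k+\ff)\dd s$. We denote the resulting motion by $X_k$, and its velocity, momentum and energy by $w_k$, $\fP^k$ and $K_k$.

Fix $T$ and $K_*$, and consider times $t\le T$ up to which $K_k\le K_*+1$. Then $w_k$ is bounded and varies by $O(1/k)$ within a step. So the jump of $K_k$ at $t_{j+1}$ is
\[\int_{t_j}^{t_{j+1}}w_k\cdot(\fF_k+\ff)\dd s+O(k^{-2}).\]
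By \eqref{trk}, the number of steps before time $t$ is at most $Ck(1+\sup_{[0,t]}\E_k)$. Summing the jumps and using \eqref{entk}, we get
\begin{equation}\label{entfk}
\E_k(t)+K_k(t)\le\E^\ini+K^\ini+\int_0^tw_k\cdot\ff\dd s+\frac{C(T,K_*)}k\Big(1+\sup_{[0,t]}\E_k\Big).
\end{equation}
For large $k$, Gronwall's lemma gives $\E_k+K_k\le C_T$, with $C_T$ independent of $K_*$. Choose $K_*>C_T$. The jumps of $K_k$ are $O(1/k)$, so the restriction on $K_k$ is never reached. The number of steps is finite, so the scheme reaches time $T$. By construction,
\begin{equation}\label{newk}
\fP^k(t)=\fP^\ini+\int_0^t(\fF_k+\ff)\dd s+O(1/k),
\end{equation}
and $\fP^k$ has uniformly bounded variation on $[0,T]$.

\subsection{Passage to the limit}
In both cases we take a diagonal subsequence with the following properties on bounded time intervals. First, $X_k\to X$ uniformly, and $w_k\to w$ boundedly almost everywhere. Second, $\fF_k\dd t\rightharpoonup\fF$ as measures. Third, $F_k\rightharpoonup F$ in $L^1_\loc(\mathrm dt\dd x;L^1((1+|v|)\dd v))$, by the entropy bound. By \eqref{leak} and \eqref{trk}, $a_k-\sigma_k\to0$ in $L^1$.

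\noindent\underline{Step 1}: the collision terms. Let $R_k=\int(1+|v|)F_k\dd v$ and $R=\int(1+|v|)F\dd v$. We have $\nu_k\lesssim(1+|v|)R_k$. For every $\ell>1$,
\[Q_k^+\le\ell F_k\nu_k+d_k/\log\ell,\]
where the entropy production density $d_k$ is bounded in $L^1$. Hence the sequences $Q_k^+/(1+R_k)$, $\1_{G_k<j}Q_k^+$ and $\1_{G_k<j}F_k\nu_k$ are weakly compact in $L^1$ on bounded sets, for each integer $j\ge2$.

So $\min(G_k,j)$ and $\T\min(G_k,j)$ are weakly compact in $L^1_\loc$. By the $L^1$ averaging lemma \cite{GLPS,DL}, the velocity averages of $\min(G_k,j)$ are strongly compact in the interior of $\D$. We let $j\to\infty$ and use equi-integrability. It follows that $\int F_k\psi\dd v\to\int F\psi\dd v$ in $L^1_\loc([0,\infty)\times\R^3)$ for continuous $\psi$ with $|\psi|\lesssim1+|v|$. In particular $R_k\to R$, and $\nu_k\to\nu_F:=\iint BF_*\dd v_*\dd\omega$, in $L^1_\loc$.

Along a subsequence, the measures $(1+|v|)F_k\dd v$ converge narrowly for almost every $(t,x)$. So do their tensor squares. Hence $\int Q_k^+\psi\dd v\to\int Q^+(F,F)\psi\dd v$ almost everywhere, for $\psi\in C_c(\R^3)$. Therefore $Q_k^+/(1+R_k)\rightharpoonup Q^+(F,F)/(1+R)$.

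Let $G^j$, $F^j$ and $Q^j$ be the weak limits of $\min(G_k,j)$, $\1_{G_k<j}F_k$ and $\1_{G_k<j}Q_k^+$. As $j\to\infty$, equi-integrability gives $G^j\uparrow G$, $F^j\uparrow F$ and $Q^j\uparrow Q^+(F,F)$. Moreover,
\begin{equation}\label{Gj}
\e\mu\,\T G^j=Q^j-F^j\nu_F,\qquad F^j\le\mu G^j .
\end{equation}

\noindent\underline{Step 2}: the wall. We describe the wall by the time, the point of $\pt\O$, and the components of $\xi$ in the frame of the body. In these variables the measure $|\xi\cdot n|\dd v\dd S\dd t$ does not depend on $k$. The sequence $a_k$ is bounded in $L^1$. As in \cite{Mi}, we use the biting lemma \cite{BC}: along a subsequence, $a_k$ converges weakly in $L^1(E_i)$ for an increasing sequence of sets $E_i$ that cover almost all of $(0,\infty)\times\pt\O$.

For $\ell\ge9$ we have $\av{\Gamma_k\1_{\Gamma_k>\ell a_k}}_+\lesssim\J_k/\log\ell$. So $\Gamma_k$ is weakly compact in $L^1(\mu(\xi)|\xi\cdot n|\dd v\dd S\dd t)$ over each $E_i$. Its limit $\Gamma$ satisfies \eqref{bc}, because $a_k-\sigma_k\to0$.

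Now pass to the limit in \eqref{green} for $\min(G_k,j)$. This shows that the end values of $G^j$ are the weak limits of those of $\min(G_k,j)$. As $j\to\infty$, they increase to the finite values $\Gamma\mu(\xi)/\mu(v)$ on the wall, and to $G^\ini$ at $t=0$.

On almost every characteristic, $\nu_F$ is locally integrable up to the endpoints. By \eqref{Gj}, the function $G^j\exp(\e^{-1}\int\nu_F\dd s)$ is nondecreasing along it. Hence $G^j$ is bounded, uniformly in $j$, on compact parts of the closed characteristic. Monotone convergence in the integrated form of \eqref{Gj} gives property (1) of Definition \ref{defK}.

\noindent\underline{Step 3}: the balance laws and the entropy. Define $\fM$ by
\[\e^{-2}\int v\otimes v\,F_k\dd v\rightharpoonup\e^{-2}\int v\otimes v\,F\dd v+\fM\]
in the sense of measures. A truncation in $v$ shows that $\fM$ is nonnegative. An admissible field for $X$ is admissible for $X_k$ when $k$ is large. By Green's formula, $F_k$ satisfies \eqref{mass} and \eqref{mom} with no defect measure, up to errors $O(\|a_k-\sigma_k\|_{L^1})$. Property (2) follows.

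For $0<\d<\frac12$, the function $\mu h(F/\mu)-(\frac12-\d)|v|^2F$ is convex in $F$ and is bounded below by an integrable function of $v$. Letting $\d\to0$, we see that every vague limit of $\fe_k$ dominates $\fe+\frac12\operatorname{tr}\fM$. In particular $\fM=\fM_t\dd t$.

The entropy production is lower semicontinuous by the argument of \cite{DL2}. Indeed, for each $\d>0$ the products $F_kF_{k*}/(1+\d R_k)$ and $F_k'F_{k*}'/(1+\d R_k)$ converge weakly, on bounded sets, to the corresponding products for $F$. The function $(y-z)\log(y/z)$ is convex and homogeneous of degree one, and we let $\d\to0$. The integral of $\J$ over each $E_i$ is lower semicontinuous because $a\,h(\Gamma/a)$ is jointly convex in $(\Gamma,a)$.

We integrate \eqref{entk}, or \eqref{entfk}, against a nonnegative test function of $t$ and let $k\to\infty$. Together with \eqref{newk}, this gives property (3). Theorem \ref{exist} is proved.\qed

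\end{document}
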